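# The Gaussian free field on the metric graph of $\mathbb Z^6$: hitting probabilities, one-arm probability and cluster volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the level set $\{\phi\ge0\}$ of the Gaussian free field on the metric graph of $\mathbb Z^6$, a critical percolation model in its upper critical dimension. By a spinal decomposition and a first-entrance identity, we find the exact asymptotics of the probability that a distant Brownian motion hits the cluster of the origin. We deduce that this cluster reaches distance $N$ with probability of order $N^{-2}\sqrt{\log N}$. This proves a conjecture of Cai and Ding [arXiv:2406.02397] and determines the power of the logarithm. Finally, we show that the cluster has at least $n$ vertices with probability asymptotic to an explicit multiple of $n^{-1/2}(\log n)^{1/4}$.

*Keywords: Gaussian free field, loop soup, upper critical dimension, spinal decomposition.*

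## 1. Introduction: model, earlier work and main results

### 1.1 The metric graph free field and its critical clusters

Let $d\ge3$, and replace each edge of $\mathbb Z^d$ by an interval, all of the same length. Brownian motion $\zeta$ on this metric graph has continuous local times $\ell_p(t)$. We normalize them so that the Green function $G(p,q)=\mathbf E_p[\ell_q(\infty)]$ agrees on vertices with the Green function $G(x,y)=G(y-x)$ of simple random walk. Put $g=G(0)$.

The Gaussian free field $\phi$ is the continuous centered Gaussian field with covariance $G$. Let $\mathcal K$ be the connected component of $0$ in $\{\phi\ge0\}$, which is empty if $\phi_0<0$, and let $|\mathcal K|$ be its number of vertices. With $B_r(x)=\{y\in\mathbb Z^d:|y-x|<r\}$ and $B_r=B_r(0)$, the one-arm probability is
$$\theta(N)=\mathbf P(\mathcal K\text{ contains a vertex outside }B_N).$$

Lupu [16] computed the two-point function and showed that $\mathcal K$ is bounded and that the level $0$ is critical. Werner [18] predicted that the geometry of the clusters changes at $d=6$. The known results depend on the dimension as follows.

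- When $3\le d\le5$, one has $\theta(N)\asymp N^{1-d/2}$. The lower bound is due to Ding and Wirth [6]. The upper bound is due to Drewitz, Prévost and Rodriguez [8] for $d=3$, and to Cai and Ding [5] for all three dimensions. Cluster volumes are treated in [9].

- When $d\ge7$, Cai and Ding [4] proved that $\theta(N)\asymp N^{-2}$ and $\mathbf P(|\mathcal K|\ge n)\asymp n^{-1/2}$.

- When $d=6$, the best bounds known to us are those of [5, 6]:
$$cN^{-2}\le\theta(N)\le CN^{-2}\exp\big(C\sqrt{\log N}\,\log\log N\big).\tag{1.1}$$
Cai and Ding [5] conjectured that $\theta(N)\asymp N^{-2}(\log N)^\delta$ for some $\delta>0$.

### 1.2 Main results in dimension 6

From now on $d=6$. Let $u(x)$ be the probability that a Brownian motion started at the vertex $x$, independent of $\phi$, hits $\mathcal K$.

**Theorem 1.1.** *As $|x|\to\infty$,*
$$u(x)\sim\frac{\sqrt{3/g}}{2\pi^2}\,\frac1{|x|^2\sqrt{\log|x|}}.$$

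The proof carries over the idea with which Bai, Chen and Lin [3] compute the local survival probability of planar critical branching random walk. They single out the leftmost particle at the target site. This expresses a known first moment as the expectation, on the survival event, of a sum along a spine. The sum diverges logarithmically and is concentrated, so it can be divided out.

Here the known first moment is $G*G$, and the leftmost particle becomes the point at which the Brownian motion first enters the cluster. The new feature is that the mean $m(R)$ of the sum up to distance $R$ is not known in advance, because its terms are themselves hitting probabilities. The identity then closes into the equation $dm/d\log R\approx27/(\pi^3m)$, which explains the square root.

Arguments of this kind go back to Lawler [14], and were developed for trees by Le Gall and Lin [15] and by Zhu [20]. Our spine comes from Dynkin's isomorphism; Werner [19] showed how such a path describes conditioned clusters. Our moment bounds are tree-graph inequalities in the spirit of Aizenman and Newman [2]. Aizenman and Duminil-Copin [1] improved a tree bound for the four-dimensional Ising model by counting contacts on many scales, and we use the same principle.

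The second theorem proves the Cai–Ding conjecture with $\delta=1/2$. It improves both bounds in (1.1).

**Theorem 1.2.** *There are constants $0<c<C<\infty$ such that, for all $N\ge2$,*
$$c\,\frac{\sqrt{\log N}}{N^2}\le\theta(N)\le C\,\frac{\sqrt{\log N}}{N^2}.$$

We do not prove that $N^2\theta(N)/\sqrt{\log N}$ converges. For the volume we do obtain the constant.

**Theorem 1.3.** *As $n\to\infty$,*
$$\mathbf P(|\mathcal K|\ge n)\sim\frac{(3/g)^{3/4}}{\pi^2}\,\frac{(\log n)^{1/4}}{\sqrt n}.$$

Hutchcroft [10, 11] found the same power $1/4$, by renormalization, for hierarchical and long-range Bernoulli percolation in their critical dimension.

Section 2 sets up the spinal decomposition and the moment bounds. Sections 3, 4 and 5 prove the three theorems in order. A concentration lemma is proved in the Appendix.

## 2. Preliminaries

### 2.1 Estimates for the 6-dimensional random walk

We write $\lesssim$ for an inequality up to a constant factor, and set
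$$\langle x\rangle=\max(1,|x|),\qquad \lambda(r)=(\log(e+r))^{-1/2},\qquad\lambda(x)=\lambda(|x|).$$
Sums over points run over vertices. It is standard [13] that
$$G(x)=3\pi^{-3}|x|^{-4}+O(|x|^{-6}),\qquad G*G(x)\sim9\pi^{-3}|x|^{-2}.\tag{2.1}$$
For $p,q<6<p+q$, fixed $i,j\ge0$ and $1\le R\le\infty$, we have
$$\sum_a\langle a\rangle^{-p}\langle y-a\rangle^{-q}\lesssim\langle y\rangle^{6-p-q},\tag{2.2}$$
$$\sum_{a\in B_R}(G\lambda^i)(a)\,(G\lambda^j)(y-a)\lesssim\frac{(\langle y\rangle\wedge R)^2}{\langle y\rangle^{4}}\,\lambda(|y|\wedge R)^{i+j}.\tag{2.3}$$
Both follow by separating the regions $|a|\le|y|/2$ and $|y-a|\le|y|/2$ from the rest.

Under $\mathbf P_x$, the Brownian motion $\zeta$ starts at $x$. Its *trace* $\gamma=(\gamma_i)$ is the sequence of vertices it visits, with immediate repetitions erased. The trace is a simple random walk. The local times $e_i$ collected at $\gamma_i$ before reaching $\gamma_{i+1}$ are i.i.d. $\mathrm{Exp}(1)$ and independent of $\gamma$.

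For $D\subset\mathbb Z^6$, let $T_D$ and $\sigma_D$ be the first times at which $\zeta$ and $\gamma$ are at a vertex outside $D$. We write $T_r,\sigma_r$ when $D=B_r$. For $x,y\in D$, define a measure on paths by
$$\mu^D_{xy}(F)=\mathbf E_x\int_0^{T_D}F(\zeta[0,t])\,d\ell_y(t).$$
The index $D$ is omitted when $D=\mathbb Z^6$.

The measure $\mu_{xy}$ has mass $G(x,y)$, and its time reversal is $\mu_{yx}$. Its trace measure $\nu_{xy}$ gives mass $12^{-n}$ to each $n$-step walk from $x$ to $y$. Given the trace, the local times $e_0,\dots,e_{\rm last}$ are again i.i.d. $\mathrm{Exp}(1)$. If $y\notin B_r(x)$ and $T=T_{B_r(x)}$, the strong Markov property gives
$$\mu_{xy}\big(F(\zeta[0,T])\,F'(\zeta[T,\cdot\,])\big)=\mathbf E_x\big[F(\zeta[0,T])\,\mu_{\zeta_Ty}(F')\big],\tag{2.4}$$
and likewise for $\nu_{xy}$.

**Lemma 2.1.** *If $f\ge0$ is adapted and non-increasing, in continuous or in discrete time respectively, then*
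$$\mathbf E_0\sum_y\int_0^{T_r}f_t\,d\ell_y(t)\ge r^2\,\mathbf E_0[f_{T_r}],\qquad \mathbf E_0\sum_{i<\sigma_r}f_i\ge r^2\,\mathbf E_0[f_{\sigma_r}].$$

*Proof.* Let $Q$ interpolate $|x|^2$ linearly along edges. Then $Q(\zeta_t)-\sum_y\ell_y(t)$ is a martingale. For $\tau=\inf\{t:f_t\le h\}$, optional stopping gives
$$\mathbf E_0\sum_y\ell_y(\tau\wedge T_r)=\mathbf E_0Q(\zeta_{\tau\wedge T_r})\ge r^2\,\mathbf P_0(f_{T_r}>h).$$
Now integrate over $h>0$. The discrete case uses the martingale $|\gamma_i|^2-i$. ∎

### 2.2 The loop soup and the spinal decomposition

Let $\mathcal L$ be the Poisson soup of Brownian loops with intensity $1/2$ on the metric graph, independent of all paths. Let $\mathcal L^D$ consist of the loops that stay in $D$ and the open edges adjacent to $D$. Denote its occupation field by $\Gamma^D$, and put $w^D=\sqrt{2\Gamma^D}$. Two points lie in the same *cluster* if a finite chain of intersecting loops joins them.

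We use the following theorem of Lupu [16]. The field $\Gamma^D$ is continuous and positive at every vertex of $D$. The clusters are bounded and are the components of $\{\Gamma^D>0\}$. Multiplying $w^D$ by independent uniform signs, one per cluster, gives the free field with zero boundary values outside $D$.

We write $\mathcal C(x)$ for the cluster of $x$, and $A\leftrightarrow A'$ if some cluster meets both sets. In expressions that carry an index $D$, connections refer to $\mathcal L^D$. Thus $\mathcal K$ is the closure of $\mathcal C(0)$ or is empty, according to an independent fair coin.

Throughout, $\iota\in\{0,1\}$ is an exponent, so that $w_y^\iota$ is either $1$ or $w_y$. Computing $\mathbf E[\phi_x\phi_y]$ and $\mathbf E[\phi_x\operatorname{sgn}\phi_y]$ gives
$$\mathbf E[w_xw_y^\iota;\,x\leftrightarrow y]=c_\iota G(x,y),\qquad c_1=1,\quad c_0=\sqrt{2/(\pi g)}.\tag{2.5}$$

The Harris–FKG inequality for Poisson processes [12] shows that, for increasing events $E$,
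$$\mathbf P(E)\lesssim\mathbf E[w_y;E]\lesssim\mathbf E[w_yw_{y'};E].\tag{2.6}$$
Given the loops of $\mathcal C(y)$, the other loops form the soup restricted to loops that avoid $\mathcal C(y)$. Hence, for every fixed set $A$,
$$\mathbf E[w_y^\iota w_{y'}^\iota;\,y\leftrightarrow A,\ y'\leftrightarrow A,\ y\not\leftrightarrow y']\le\mathbf E[w_y^\iota;y\leftrightarrow A]\;\mathbf E[w_{y'}^\iota;y'\leftrightarrow A].\tag{2.7}$$

**Proposition 2.2.** *For $x,y\in D$ and measurable $F\ge0$,*
$$\mathbf E\big[w^D_xw^D_y\,F(\Gamma^D);\,x\leftrightarrow y\big]=\int\mu^D_{xy}(d\zeta)\,\mathbf E\big[F(\Gamma^D+\ell(\zeta))\big].$$

*Proof.* By Lupu's theorem, the left side is $\mathbf E[\phi_x\phi_yF(\phi^2/2)]$ for the free field in $D$. The claim is then Dynkin's isomorphism [17, Section 8.1]. ∎

We call $\zeta$ the *spine* and put $\hat w^D=\sqrt{2\Gamma^D+2\ell(\zeta)}$. The local time of $\zeta$ is positive exactly in the interior of its range. So the cluster of $x$ for $\Gamma^D+\ell(\zeta)$ consists of this interior and of the clusters of $\mathcal L^D$ that meet it. Its vertices are those $z$ with $z\leftrightarrow\zeta$.

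For a vertex set $A$ and a path $\zeta$ starting at $a$, define, averaging over the soup only,
$$q_D(a,A,\zeta)=\mathbf E\big[\mathbf 1\{A\not\leftrightarrow\zeta\}/\hat w_a^D\big].$$
This decreases when $D$ or $A$ is enlarged, or when $\zeta$ is prolonged. Proposition 2.2 gives
$$\mathbf E[w^D_y;\,y\leftrightarrow a,\ y\not\leftrightarrow A]=\int\mu^D_{ay}(d\zeta)\,q_D(a,A,\zeta).\tag{2.8}$$

Let $A^+$ be the set of vertices within distance $1$ of $A$. If two paths intersect or meet a common cluster, then their traces $\gamma,\beta$ satisfy $\gamma^+\leftrightarrow\beta^+$. The next lemma therefore lets us replace paths by their traces in upper bounds.

**Lemma 2.3.** *For vertex sets $A,A'$ and an increasing function $F\ge0$ of $\mathcal L$,*
$$\mathbf E[F;\,A'\leftrightarrow A^+]\lesssim\mathbf E[F;\,A'\leftrightarrow A].$$

*Proof.* Suppose that $A'\leftrightarrow A^+$ but $A'\not\leftrightarrow A$. Then some $a\in A$ has a neighbor $b\leftrightarrow A'$. The loops visiting both $a$ and $b$ have intensity $c>0$. Adding one of them creates the connection $A'\leftrightarrow A$, and the added loop is pivotal for it. The Mecke formula [12] gives
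$$c\,\mathbf E[F;A'\leftrightarrow A^+,A'\not\leftrightarrow A]\le\mathbf E\big[F\cdot\#\{\text{pivotal loops that visit }A\};\,A'\leftrightarrow A\big].$$
The number on the right is at most $1$, because a chain from $A'$ can be stopped at its first loop that visits $A$. ∎

### 2.3 Moments of the mass attached to a path

Let $\zeta$ be a Brownian motion and $\gamma'$ an independent simple random walk, both started at $0$. For $r\ge1$, set
$$v_r=\mathbf E\,q_{B_r}\big(0,\gamma'[1,\sigma_r],\zeta[0,T_r]\big),\qquad \bar v_R=\sup_{1\le r\le R}(r/R)^{1/2}v_r .$$
The function $v_r$ is non-increasing. For $r=1$ the avoidance constraint is void, so $0<v_1<\infty$. We also put
$$v(a;x,y)=v_\rho,\qquad\text{where }\rho=\rho(a;x,y)=\max\big\{1,\tfrac1{10}\min(|a-x|,|a-y|)\big\}.$$

**Lemma 2.4.** *For all vertices $x,a,y$,*
$$\mathbf E_x[w_y;\ \gamma\text{ first enters }\mathcal C(y)\text{ at }a]\lesssim G(x,a)G(a,y)\,v(a;x,y).\tag{2.9}$$
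*Let $x\in S\subset\mathbb Z^6$ and $\psi\ge0$, and set*
$$Y=\sum_y\psi(y)w_y^\iota\,\mathbf 1\{y\leftrightarrow\zeta[0,T_S)\},\qquad\Psi(x,a)=G(x,a)\sum_y\psi(y)G(a,y)v(a;x,y).$$
*Then*
$$\mathbf E_xY\lesssim\sum_{a\in S}\Psi(x,a),\tag{2.10}$$
$$\mathbf E_x\big[\mathbf E[Y|\zeta]^2\big]\lesssim\sum_{a,b\in S}\Psi(x,a)\Psi(a,b),\tag{2.11}$$
$$\mathbf E_x\operatorname{Var}(Y|\zeta)\lesssim\sum_{a\in S}\sum_{b,y,y'}G(x,a)G(a,b)G(b,y)G(b,y')\,\psi(y)\psi(y')\,v(a;x,b)\,v(b;y,a).\tag{2.12}$$

*Proof.* The bound (2.9) is trivial if $a=y$. Otherwise, let $\gamma^-$ denote a finite walk $\gamma$ without its last term. By (2.8), the left side of (2.9) equals
$$\int\nu_{xa}(d\gamma)\int\mu_{ay}(d\zeta)\,q(a,\gamma^-,\zeta).$$
Keep only the loops in $B_\rho(a)$, and stop $\zeta$ and the reversal of $\gamma$ when they leave this ball. This increases the integrand. If $\rho=1$, we simply drop the avoidance constraint. Applying (2.4) to the stopped paths gives (2.9).

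For a vertex set $A$, let $F(A)=\sum_y\psi(y)\mathbf E[w_y;y\leftrightarrow A]$. By (2.6) and Lemma 2.3,
$$\mathbf E[Y|\zeta]\lesssim F(\gamma[0,\sigma_S))=\sum_{i<\sigma_S}\Delta_i,\qquad\Delta_i=F(\gamma[0,i])-F(\gamma[0,i)).$$
By (2.9), $\mathbf E_x\sum_i\Delta_i\mathbf 1\{\gamma_i=a\}\lesssim\Psi(x,a)$, which proves (2.10). Since $F$ is subadditive,
$$F(\gamma[0,\sigma_S))^2\le2\sum_{i<\sigma_S}\Delta_i\,F(\gamma[i,\sigma_S)).$$
The Markov property at time $i$ now gives (2.11).

By (2.7) and (2.6),
$$\mathbf E_x\operatorname{Var}(Y|\zeta)\lesssim\sum_{y,y'}\psi(y)\psi(y')\,\mathbf E_x\big[w_yw_{y'};\ y\leftrightarrow y',\ y\leftrightarrow\zeta[0,T_S)\big].$$
Proposition 2.2 and two applications of Lemma 2.3 bound the last expectation by a constant times $\int\nu_{yy'}(d\beta)\,\mathbf P_x(\gamma[0,\sigma_S)\leftrightarrow\beta)$. If a cluster meets both walks, let $a$ and $b$ be the points at which they first enter it. The integral is then at most
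$$\sum_{a\in S}\sum_bG(b,y')\int\nu_{xa}(d\gamma)\,\nu_{yb}(d\beta)\;\mathbf P\big(a\leftrightarrow b,\ a\not\leftrightarrow\gamma^-\cup\beta^-\big).$$

If $|a-b|\le10$, we bound the probability by $1$; in this case both factors $v$ in (2.12) equal $v_1$. If $|a-b|>10$, let $U$ and $U'$ be the balls about $a$ and $b$ with radii $\rho(a;x,b)$ and $\rho(b;y,a)$. The soups in $U$ and $U'$ are independent. By Proposition 2.2, the probability is at most
$$\int\mu_{ab}(d\zeta)\,q_U(a,\gamma^-,\zeta')\,q_{U'}(b,\beta^-,\zeta'').$$
Here $\zeta'$ is $\zeta$ stopped on leaving $U$, and $\zeta''$ is the reversal of $\zeta$ stopped on leaving $U'$. Apply (2.4) at both ends of $\zeta$, and to the reversals of $\gamma$ and $\beta$. The integral over the three paths is
$$\lesssim G(x,a)G(a,b)G(y,b)\,v(a;x,b)\,v(b;y,a),$$
which proves (2.12). ∎

We next consider the mass attached to a walk by the loops in a ball:
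$$Y_R=\sum_{y\in B_R}w_y^{B_R}\,\mathbf 1\{y\leftrightarrow\gamma[0,\sigma_R)\text{ in }\mathcal L^{B_R}\}.$$

**Lemma 2.5.** *For $R\ge1$, we have $\mathbf E_0Y_R\ge(R/4)^4v_{2R}$ and $\mathbf E_0Y_R^2\lesssim R^8\bar v_R^2$. Consequently,*
$$\mathbf P_0\big(Y_R\ge cR^4v_{2R}\big)\ge c\,(v_{2R}/\bar v_R)^2.\tag{2.13}$$

*Proof.* Decompose according to the first time $i$ at which $\gamma$ enters the cluster of $y$, and apply (2.8) with $D=B_R$. Put $\gamma'_j=\gamma_{i-j}-\gamma_i$. If $\gamma'[0,i]\subset B_{R/4}$, then $i<\sigma_R$ and $B_{R/4}(\gamma_i)\subset B_R\subset B_{2R}(\gamma_i)$. By monotonicity and translation invariance,
$$\mathbf E_0Y_R\ge\mathbf E\sum_{i<\sigma_{R/4}(\gamma')}\ \sum_y\int_0^{T_{R/4}}q_{B_{2R}}\big(0,\gamma'[1,i],\zeta[0,t]\big)\,d\ell_y(t).$$
Lemma 2.1, applied first in $t$ and then in $i$, gives the lower bound.

For the second moment, note that $Y_R\le Y$, where $Y$ is defined with $S=B_R$, $\psi=\mathbf 1_{B_R}$ and $\iota=1$. Put $\kappa(x)=\max(1,R/\langle x\rangle)^{1/2}$. Then
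$$v(a;x,y)\lesssim\bar v_R\,\kappa(a-x)\kappa(a-y),\qquad\sum_{y\in B_R}(G\kappa^2)(b-y)\lesssim\frac{R^2}{(1+|b|/R)^{4}}.\tag{2.14}$$
Hence $\sum_{a\in S}\Psi(x,a)\lesssim R^4\bar v_R$ for every $x$, which bounds (2.11). In (2.12), sum over $y,y',b,a$ in this order. Each sum contributes a factor $R^2$. Finally, (2.13) is the Paley–Zygmund inequality. ∎

A long spine carries many independent copies of these variables.

**Lemma 2.6.** *Let $s_k,t_k\ge1$, for $1\le k\le n$, satisfy $t_k+s_k+3\le t_{k+1}-s_{k+1}$ for $k<n$. Let $r\ge t_n+s_n+2$. Suppose that $\psi\ge0$, and that $\psi(y)\ge\psi_k\ge0$ whenever $t_k-s_k\le|y|\le t_k+s_k+1$. Then, for $|z|\ge3r$ and $h>0$,*
$$\mathbf E\Big[(1+w_0)(1+w_z);\ 0\leftrightarrow z,\ \sum_{y\in\mathcal C(0)}\psi(y)w_y<h\Big]\lesssim G(z)\,\mathbf P\Big(\sum_{k\le n}\psi_kY^{(k)}<h\Big),$$
*where the $Y^{(k)}$ are independent and $Y^{(k)}$ has the law of $Y_{s_k}$ under $\mathbf P_0$.*

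*Proof.* Apply Proposition 2.2. The weight becomes $(1+\hat w_0^{-1})(1+\hat w_z^{-1})$, which is at most $(1+e_0^{-1/2})(1+e_{\rm last}^{-1/2})$.

Let $U_k$ be the ball of radius $s_k$ about $\zeta(T_{t_k})$. Define $Y^{(k)}$ as $Y_{s_k}$ was defined, using the loops in $U_k$ and the trace from time $T_{t_k}$ until the next exit from $U_k$. The weighted mass of the cluster of the spine is at least $\sum_k\psi_kY^{(k)}$.

The balls $U_k$ lie in separated shells. Each is left before the next one is started, and before time $T_r$. Under $\mathbf P_0$, the variables $e_0,Y^{(1)},\dots,Y^{(n)}$ are therefore independent with the stated laws. Apply (2.4) at time $T_r$, and note that $e_0^{-1/2}$ and $e_{\rm last}^{-1/2}$ are integrable. ∎

## 3. Hitting probability: proof of Theorem 1.1

Define
$$f_\iota(y)=\mathbf E_0[w_y^\iota;\,y\leftrightarrow\zeta[0,\infty)],\qquad m_\iota(R)=\sum_{y\in B_R}G(y)f_\iota(y),$$
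so that $u=f_0/2$. For a cluster $\mathcal C$ and a point $p$ of the metric graph, let
$$M_\iota(\mathcal C,p)=\sum_{x\in\mathcal C}G(p,x)\,w_x^\iota .$$

Let $H$ be either the hitting time of the closure of $\mathcal C(y)$ by $\zeta$, or the first time at which $\zeta$ is at a vertex of $\mathcal C(y)$. Compute the mean of $w_y^\iota\sum_{x\in\mathcal C(y)}w_x\ell_x(\infty)$ in two ways, by (2.5) and by the strong Markov property at $H$. This gives the identity on which the proof rests:
$$c_\iota\,G*G(y)=\mathbf E_0\big[w_y^\iota\,M_1(\mathcal C(y),\zeta_H);\ H<\infty\big].\tag{3.1}$$

**Step 1.** We prove the upper bound
$$v_r\lesssim\lambda(r).\tag{3.2}$$

Let $R$ be large, let $n$ be the largest integer with $4^{n+1}\le\sqrt R$, and put $v=v_{2R}$. We must show that $v\lesssim n^{-1/2}$, so we may assume that $v\ge n^{-1/2}$.

Let $j=\lceil\log_2n\rceil$, and call $k\in(j,n]$ *good* if $v_{4^{k-1-j}}\le2v_{4^k}$. The ratios $v_{4^{k-1-j}}/v_{4^k}$ are at least $1$, and their product telescopes to at most $(v_1/v)^{j+1}$. So all but $O((\log n)^2)$ of the indices $k\le n$ are good.

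If $k$ is good and $s_k=4^{k-1}$, then
$$\bar v_{s_k}\le\max(2v_{4^k},\,2^{-j}v_1)\lesssim v_{2s_k}.$$
Thus (2.13) gives $\mathbf P_0(Y_{s_k}\ge cs_k^4v)\ge c$. Apply Lemma 2.6 with $t_k=4^k$, $r=\sqrt R$, $\psi=G$ and $\psi_k=cs_k^{-4}$. By the Chernoff bound for binomial variables, there is $c'>0$ such that, with $h=c'nv$,
$$\mathbf E[w_y;\ a\leftrightarrow y,\ M_1(\mathcal C(a),a)<h]\lesssim R^{-c'}G(a,y)\qquad\text{if }|a-y|\ge3\sqrt R.$$
For all $a$ and $y$, the left side is $\lesssim G(a,y)$ by (2.5).

Now use (3.1), with $H$ the first visit to a vertex of $\mathcal C(y)$, and split according to whether $M_1(\mathcal C(y),\zeta_H)\ge h$. Together with Lemma 2.5, this yields
$$\begin{aligned}R^4v&\lesssim\sum_{y\in B_R}\mathbf E_0[w_y;H<\infty]\\
&\le\frac1h\sum_{y\in B_R}G*G(y)+\sum_{y\in B_R}\sum_aG(a)\,\mathbf E[w_y;\,a\leftrightarrow y,\ M_1(\mathcal C(a),a)<h]\\
&\lesssim\frac{R^4}{nv}+R^{4-c'}+R^3 .\end{aligned}$$
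Hence $v^2\lesssim1/n$, which proves (3.2).

It follows that $v(a;x,y)\lesssim\lambda(a-x)+\lambda(a-y)$. By (2.10) and (2.3),
$$f_\iota(y)\lesssim\langle y\rangle^{-2}\lambda(y),\qquad m_\iota(2R)-m_\iota(R)\lesssim\lambda(R).\tag{3.3}$$

**Step 2.** We now replace $M_1$ by $m_1$ in (3.1). Let $E(a)$ be the union of the closed edges at a vertex $a$. For $\varepsilon\in(0,1)$ and $s\ge1$, put
$$\Theta^\iota_s(a)=\max_{p\in E(a)}\Big(\big|M_\iota(\mathcal C(a),p)-m_\iota(s)\big|-\frac{\varepsilon}{\lambda(s)}\Big)_+ .$$
The following lemma is proved in the Appendix, using only Section 2 and Step 1.

**Lemma 3.1.** *For each $\varepsilon$ there is a bounded function $\eta$, tending to $0$ at infinity, such that for all $z$ and all $s\ge1$,*
$$\mathbf E\big[(1+w_z)\Theta_s^\iota(0);\,0\leftrightarrow z\big]\lesssim G(z)\Big\{\eta(z)+\lambda(s)\Big(1+\Big|\log\frac s{\langle z\rangle}\Big|\Big)\Big\}.$$

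Take $s=|y|$, and let $H$ be the hitting time of the closure of $\mathcal C(y)$. Almost surely, $H<\infty$ if and only if $y\leftrightarrow\zeta[0,\infty)$. In that case $\zeta_H\in E(a)$ for some vertex $a\in\mathcal C(y)$. Since $\zeta$ hits $E(a)$ with probability $\lesssim G(a)$, the identity (3.1) gives
$$\big|c_\iota\,G*G(y)-m_1(s)f_\iota(y)\big|\le\frac{\varepsilon f_\iota(y)}{\lambda(s)}+C\sum_aG(a)\,\mathbf E\big[w_y^\iota\,\Theta^1_s(a);\,a\leftrightarrow y\big].$$
The first term is at most $C\varepsilon|y|^{-2}$ by (3.3). The second is $o(|y|^{-2})$ by Lemma 3.1 and (2.2). As $\varepsilon$ is arbitrary,
$$m_1(|y|)\,f_\iota(y)\sim9\pi^{-3}c_\iota\,|y|^{-2}.\tag{3.4}$$

The unit sphere of $\mathbb R^6$ has area $\pi^3$. Therefore, by (2.1), (3.3) and (3.4),
$$m_1(2R)^2-m_1(R)^2=\sum_{R\le|y|<2R}G(y)f_1(y)\big(2m_1(|y|)+O(\lambda(R))\big)\longrightarrow\frac{54}{\pi^3}\log2 .$$
Summing over dyadic $R$ and returning to (3.4), we obtain
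$$m_\iota(R)\sim c_\iota\sqrt{\frac{54\log R}{\pi^3}},\qquad f_\iota(y)\sim c_\iota\sqrt{\frac3{2\pi^3}}\,\frac1{|y|^2\sqrt{\log|y|}}.\tag{3.5}$$
Since $u=f_0/2$ and $c_0=\sqrt{2/(\pi g)}$, Theorem 1.1 follows. ∎

## 4. Cai–Ding conjecture: proof of Theorem 1.2

It suffices to treat large $N$. Note that $2\theta(N)=\mathbf P(0\leftrightarrow\mathbb Z^6\setminus B_N)$, and that $\bar v_R\lesssim\lambda(R)$ by (3.2).

### 4.1 Lower bound

Let $W=\sum_{y\in B_{2N}\setminus B_N}w_y\mathbf 1\{0\leftrightarrow y\}$. By (2.5), $\mathbf EW\gtrsim N^2$.

Apply Lemma 2.4 with $S=\{0\}$ and $\psi=\mathbf 1_{B_{2N}}$, so that $W\le Y$. The right side of (2.11) is $\lesssim N^4$. In (2.12), bound $v(0;0,b)$ by $v_1$, and use (2.14) for the other factor. This gives $\mathbf EW^2\lesssim N^6\lambda(N)$. Hence
$$2\theta(N)\ge\frac{(\mathbf EW)^2}{\mathbf EW^2}\gtrsim\frac1{N^2\lambda(N)}.$$

### 4.2 Upper bound

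**Step 1.** We show that $v_r\gtrsim\lambda(r)$. Fix $\delta\in(0,1/20)$ and let $|y|$ be large. By (3.5) and (2.10),
$$|y|^{-2}\lambda(y)\lesssim\sum_aG(a)G(y-a)\,v(a;0,y)\lesssim|y|^{-2}\big(\delta^2\lambda(\delta|y|)+v_{\delta|y|}\big).$$
Here we used (3.2) where $\min(|a|,|y-a|)\le10\delta|y|$, and monotonicity elsewhere. The implied constants do not depend on $\delta$. Taking $\delta$ small proves the claim.

By (2.13), there is now a constant $c_*>0$ such that
$$\mathbf P_0\big(Y_s\ge c_*s^4\lambda(s)\big)\ge c_*\qquad\text{for all }s\ge1.\tag{4.1}$$

**Step 2.** We show that a long cluster is unlikely to have small mass. For $j\ge0$, set
$$r_j=2^{-j-2}N,\qquad s_j=2^{-j-3}r_j,\qquad h_j=c_*s_j^4\lambda(N)=256^{-j}h_0,$$
$$A_j=\big\{x:\big||x|-N\big|\le2r_j\big\},\qquad W_j=\sum_{x\in A_j}w_x\mathbf 1\{0\leftrightarrow x\}.$$
Let $J$ be the largest index with $s_J\ge2$, so that $2^J\asymp\sqrt N$.

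Let $j\le J$ and $x\in A_{j+1}$. Then $B_{r_j}(x)\subset A_j$ and $|x|\ge3r_j$. Apply Lemma 2.6, centered at $x$, with $r=r_j$ and $\psi=\mathbf 1_{B_{r_j}}$. Use $2^j$ balls, all of radius $s_j$, at distances $t_k=4ks_j$. By (4.1),
$$\mathbf E[1+w_x;\ 0\leftrightarrow x,\ W_j<h_j]\lesssim N^{-4}e^{-c_*2^j}.\tag{4.2}$$

If $\mathcal C(0)$ contains a vertex outside $B_N$, then it meets $A_{J+1}$. So one of the following events occurs:

- $W_0\ge h_0$;
- $W_j<h_j$ and $W_{j+1}\ge h_{j+1}$ for some $j<J$;
- $W_J<h_J$ and $0\leftrightarrow A_{J+1}$.

For the first two we use Markov's inequality, with (2.5) and (4.2) respectively. For the third we use a union bound and (4.2). As $|A_j|\lesssim N^6$, we get
$$\theta(N)\lesssim\frac{N^2}{h_0}\Big(1+\sum_{j\ge0}256^{j+1}e^{-c_*2^j}\Big)+N^2e^{-c\sqrt N}\lesssim\frac1{N^2\lambda(N)}.$$
This proves Theorem 1.2. ∎

## 5. Cluster volume: proof of Theorem 1.3

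Write $\mathcal C=\mathcal C(0)$. Let $\mathsf e$ be the equilibrium measure of its closure, so that $\int G(p,x)\,\mathsf e(dp)=1$ for $x\in\mathcal C$. Its total mass is $\operatorname{cap}(\mathcal C)$. Drewitz, Prévost and Rodriguez [7] proved that $\operatorname{cap}(\mathcal K)$ has density $(2\pi t\sqrt{gt-1})^{-1}$ on $(1/g,\infty)$. In particular,
$$\mathbf P(\operatorname{cap}(\mathcal K)>t)\sim\frac1{\pi\sqrt{gt}}.\tag{5.1}$$

Summing the equilibrium identity over the vertices of $\mathcal C$ gives $|\mathcal C|=\int M_0(\mathcal C,p)\,\mathsf e(dp)$. The same identity shows that $\mathsf e(E(a))\lesssim1$ for each vertex $a\in\mathcal C$. Therefore
$$\big||\mathcal C|-m_0(s)\operatorname{cap}(\mathcal C)\big|\le\frac\varepsilon{\lambda(s)}\operatorname{cap}(\mathcal C)+C\sum_{a\in\mathcal C}\Theta^0_s(a).\tag{5.2}$$

Choose $s$ by $s^4=n\sqrt{\log n}$, and put $p_n=s^2/n=n^{-1/2}(\log n)^{1/4}$. Fix $L\ge1$. By Theorem 1.2, for large $n$, the probability that $\mathcal C$ has a vertex outside $B_{Ls}$ is at most $CL^{-2}p_n$. By Lemma 3.1 and translation invariance,
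$$\mathbf E\sum_{a\in\mathcal C\cap B_{Ls}}\Theta_s^0(a)=o(s^2).$$
So the last term of (5.2) is at most $\varepsilon n$, except on an event of probability $(CL^{-2}+o(1))p_n$.

By (3.5),
$$m_0(s)\sim\Big(\frac{27\log n}{\pi^4g}\Big)^{1/2}\asymp\frac1{\lambda(s)}.$$
Outside the exceptional event, $\{|\mathcal C|\ge n\}$ thus lies between the two events $\{m_0(s)\operatorname{cap}(\mathcal C)>(1\pm C\varepsilon)n\}$. Use (5.1), let $n\to\infty$, and then let $\varepsilon\to0$ and $L\to\infty$. We conclude that
$$\mathbf P(|\mathcal K|\ge n)\sim\frac1\pi\sqrt{\frac{m_0(s)}{gn}}\sim\frac{(3/g)^{3/4}}{\pi^2}\,p_n .$$
This proves Theorem 1.3. ∎

## A. Appendix

*Proof of Lemma 3.1.* Fix $\iota$, and drop it from $f$, $m$, $M$ and $\Theta$. Let
$$X_R=\sum_yG(y)\,w_y^\iota\,\mathbf 1\{y\leftrightarrow\zeta[0,T_R)\}.$$
This is the variable $Y$ of Lemma 2.4 for $\psi=G$ and $S=B_R$. For this choice, (3.2) and (2.3) give
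$$\Psi(x,a)\lesssim G(x,a)\,\langle a\rangle^{-2}\big(\lambda(a-x)+\lambda(a)\big).\tag{A.1}$$

**Step 1: the mean.** We claim that, for $x\in B_R$,
$$\mathbf E_xX_R\le m(R)-m(|x|)+O(\lambda(x)),\qquad\mathbf E_0X_R=m(R)+O(\lambda(R)).\tag{A.2}$$

Write $\mathbf E_xX_R=\sum_yG(x+y)F_x(y)$, where
$$F_x(y)=\mathbf E_x\big[w^\iota_{x+y};\,x+y\leftrightarrow\zeta[0,T_R)\big]\le f(y).$$
There are three regions.

- The region $|y|<2|x|$ contributes $O(\lambda(x))$, by (3.3). It is empty if $x=0$.
- For $2|x|\le|y|<2R$, we have $G(x+y)\le G(y)+C|x|\langle y\rangle^{-5}$. This region contributes at most $m(2R)-m(2|x|)+O(\lambda(x))$, with no error term if $x=0$.
- For $|y|\ge2R$, (2.10) and (2.3) give $F_x(y)\lesssim R^2|y|^{-4}\lambda(R)$. This region contributes $O(\lambda(R))$.

This proves both upper bounds. For the lower bound, let $|y|<R/2$. Then
$$f(y)-F_0(y)\le\mathbf E_0f(y-\zeta_{T_R})\lesssim R^{-2}\lambda(R).$$
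Multiplying by $G(y)$ and summing completes the proof of (A.2).

**Step 2: the variance.** We claim that, for $R=2^n$ with $n\ge2$,
$$\mathbf E_0\big[(X_R-m(R))^2\big]\lesssim\log n.\tag{A.3}$$

In (2.12), sum over $y'$, $y$ and $a$ using (2.3). This gives
$$\mathbf E_0\operatorname{Var}(X_R|\zeta)\lesssim\sum_b\frac{(\langle b\rangle\wedge R)^2}{\langle b\rangle^{8}}\,\lambda(|b|\wedge R)^2\lesssim\log n.$$

It remains to treat $\Phi_k=\mathbf E[X_{2^k}|\zeta]$. Put $\Phi_{-1}=0$, $\Delta_k=\Phi_k-\Phi_{k-1}\ge0$ and $\alpha_k=\mathbf E_0\Phi_k$. By (A.2), $\mathbf E_0\Delta_k\lesssim(k+1)^{-1/2}$. Subadditivity, the Markov property and (A.2) give
$$\mathbf E_0\big[\Phi_n-\Phi_k\,\big|\,\zeta[0,T_{2^k}]\big]\le\alpha_n-\alpha_k+C(k+1)^{-1/2}.$$

We also need to bound $\mathbf E_0\Delta_k^2$. Let $r=2^k$. For $|y|\le2r$ we have $\lambda(y)\lesssim\lambda(r)(r/\langle y\rangle)^{1/2}$. So (A.1) and two applications of (2.2) give, for $x\in B_r$,
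$$\sum_{a,b\in B_r}\Psi(x,a)\Psi(a,b)\lesssim\lambda(r)\sum_{a\in B_r}\Psi(x,a)\Big(\frac r{\langle a\rangle}\Big)^{1/2}\lesssim\lambda(r)^2\,\frac r{\langle x\rangle}.$$
By subadditivity, we may apply (2.11) to the path between $T_{r/2}$ and $T_r$, or to $\zeta[0,T_1)$ if $k=0$. Its starting point satisfies $\langle x\rangle\ge r/2$, so $\mathbf E_0\Delta_k^2\lesssim1/(k+1)$.

Now $\Phi_n^2=\sum_{k\le n}\Delta_k^2+2\sum_{k<n}\Delta_k(\Phi_n-\Phi_k)$. Therefore
$$\mathbf E_0\Phi_n^2\le2\sum_{k<n}(\alpha_k-\alpha_{k-1})(\alpha_n-\alpha_k)+C\log n\le\alpha_n^2+C\log n.$$
Together with (A.2), this proves (A.3).

**Step 3: a spine ending at $z$.** Let $s=|z|$ be large. Choose $R=2^n\in(s/6,s/3]$, and put $t=\varepsilon/(3\lambda(s))$.

Apply Proposition 2.2 to the expectation in the lemma. The weight becomes
$$\hat w_0^{-1}(1+\hat w_z^{-1})\le\xi\,(1+e_{\rm last}^{-1/2}),\qquad \xi=(2\Gamma_0+2e_0)^{-1/2}.$$
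The quantity $M(\mathcal C(0),p)$ becomes $\hat M(p)=\sum_yG(p,y)\hat w_y^\iota\mathbf 1\{y\leftrightarrow\zeta\}$.

For $p\in E(0)$, we have $|G(p,y)-G(y)|\lesssim\langle y\rangle^{-5}$, by (2.1) and the linearity of $G(\cdot,y)$ on edges. Also $0\le\hat w_y-w_y\le\sum_{i:\gamma_i=y}\sqrt{2e_i}$. Hence $|\hat M(p)-X_R|\le C(Z_R+Z')$, where
$$Z_R=\sum_{i<\sigma_R}G(\gamma_i)\sqrt{e_i}+\sum_y\langle y\rangle^{-5}w_y^\iota\,\mathbf 1\{y\leftrightarrow\gamma[0,\sigma_R)^+\},$$
$$Z'=\sum_{i\ge\sigma_R}G(\gamma_i)\sqrt{e_i}+\sum_yG(y)\,w_y^\iota\,\mathbf 1\{y\leftrightarrow\gamma[\sigma_R,\cdot\,]^+\}.$$
Since $|m(s)-m(R)|\le t$, the variable $\Theta_s(0)$ becomes at most
$$\big(|X_R-m(R)|-t\big)_++(CZ_R-t)_++CZ'.$$

By (2.4), the first two terms contribute at most a constant times
$$G(z)\Big(\mathbf E_0\big[\xi\,(|X_R-m(R)|-t)_+\big]+\mathbf E_0\big[\xi\,(CZ_\infty-t)_+\big]\Big).$$
We have $\mathbf P(\Gamma_0+e_0<h)\lesssim h^{3/2}$, so $\xi\in L^{5/2}$. By Hölder's inequality and (A.3), the first expectation is $\lesssim(t^{-1/3}\log n)^{3/5}$, which tends to $0$.

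For the second expectation, note that $\xi\le e_0^{-1/2}$, and that $e_0$ is independent of the trace and the soup. A union bound with (2.5) and (2.6) gives
$$\mathbf E_0[\xi Z_\infty]\lesssim\sum_yG(y)^2+\sum_y\langle y\rangle^{-5}\,G*G(y)<\infty .$$
So the second expectation tends to $0$ by dominated convergence.

For $Z'$, use (2.4), integrate out the local times $e_i$, and apply (2.6), Lemma 2.3 and (2.9). Its contribution is at most a constant times
$$\max_{R\le|x|<R+1}\ \sum_b\big(G(x,b)G(b)+\Psi(x,b)\big)\,G(b,z)\lesssim s^{-4}\lambda(s).$$
The last bound follows from (A.1). The points $0,x,z$ are at mutual distances of order $s$, the singularity at each has exponent less than $6$, and the summand is $O(|b|^{-10}\lambda(s))$ for $|b|\ge2s$.

We have shown that
$$\eta(z):=G(z)^{-1}\,\mathbf E\big[(1+w_z)\Theta_{\langle z\rangle}(0);\,0\leftrightarrow z\big]\longrightarrow0 .$$
Each $\eta(z)$ is finite by (2.5) and (2.6), so $\eta$ is bounded.

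Finally, (3.3) implies that for all $r,s\ge1$,
$$|m(s)-m(r)|+\Big|\frac1{\lambda(s)}-\frac1{\lambda(r)}\Big|\lesssim\lambda(s)\Big(1+\Big|\log\frac sr\Big|\Big).$$
The left side bounds $\Theta_s(0)-\Theta_r(0)$. Taking $r=\langle z\rangle$ and using $\mathbf E[1+w_z;\,0\leftrightarrow z]\lesssim G(z)$ completes the proof. ∎
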